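\documentclass[12pt]{amsart}
\usepackage{amssymb,a4wide,hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{example}[theorem]{Example}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\newcommand{\ZZ}{\mathbb{Z}}
\newcommand{\NN}{\mathbb{N}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\kk}{\Bbbk}
\newcommand{\fog}{\mathfrak{g}}
\newcommand{\fob}{\mathfrak{b}}
\newcommand{\foh}{\mathfrak{h}}
\newcommand{\fop}{\mathfrak{p}}
\newcommand{\fot}{\mathfrak{t}}
\newcommand{\shA}{\mathcal{A}}
\newcommand{\shO}{\mathcal{O}}
\newcommand{\shP}{\mathcal{P}}
\newcommand{\shS}{\mathcal{S}}
\newcommand{\shX}{\mathcal{X}}
\newcommand{\Hom}{\operatorname{Hom}}
\newcommand{\End}{\operatorname{End}}
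\newcommand{\Ext}{\operatorname{Ext}}
\newcommand{\Ind}{\operatorname{Ind}}
\newcommand{\RInd}{\operatorname{RInd}}
\newcommand{\Sym}{\operatorname{Sym}}
\newcommand{\Spec}{\operatorname{Spec}}
\newcommand{\Pol}{\operatorname{Pol}}

\begin{document}

\title[Quiver Hecke algebras and coherent sheaves]
{Quiver Hecke algebras of symmetrizable type and coherent sheaves}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle
\tableofcontents

\section*{Introduction.}

Khovanov and Lauda \cite{KL1,KL2} and Rouquier \cite{Rou1} attached to
every symmetrizable Cartan matrix a family of graded algebras $R(\beta)$,
the quiver Hecke or KLR algebras. Their projective modules categorify
one half of the corresponding quantum group. The algebras are given by
generators and relations, and the relations depend on a choice of
polynomials $Q_{ij}(u,v)$.

When the Cartan matrix is symmetric and each $Q_{ij}$ is, up to sign, a
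power of $u-v$, the relations have a geometric origin. Varagnolo and
Vasserot \cite{VV} and Rouquier \cite{Rou2} proved that $R(\beta)$ is then
the Ext algebra of Lusztig's complex on the stack of representations of a
quiver, the direct image of the constant sheaf from the stack of
representations with a complete flag. Maksimau \cite{Mak} extended this to
coefficients of positive characteristic.

This description is tied to the symmetric case. The polynomial generators
of $R(\beta)$ appear in it as first Chern classes, so they all have the
same degree, and $Q_{ij}$ appears as an Euler class, so it is a product
of linear forms. For other Cartan matrices one needs polynomials such as
$u^2-v$ or $u^3-v^2$. Quivers with an automorphism produce the quantum
group in these types \cite{Lus}, but the resulting categorification is
built from the KLR algebras of the unfolded, symmetric, matrix; see
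McNamara \cite{McN}. So the following question has remained: is every KLR
algebra the Ext algebra of a sheaf on a moduli space of representations?

We show that it is, provided one uses coherent sheaves. The polynomial
generators will be functions rather than cohomology classes, and a
function can be given any degree. Consider representations of a quiver
with an additional operator $x_i$ at each vertex, and ask that the linear
map $a$ on an arrow $i\to j$ be annihilated by $Q_{ij}(x_i,x_j)$. For
$Q_{ij}=u^3-v^2$ the condition is $ax_i^3=x_j^2a$. These objects form a
derived stack $\shX_\beta$. Let $\shS_\beta$ be the direct image of the
structure sheaf from the stack of such objects with a complete flag.
The main theorem, stated in \S 3, says the following, for every
symmetrizable Cartan matrix, every choice of the $Q_{ij}$ and every ground
field.
\begin{enumerate}
\item The groups $\Ext^n(\shS_\beta,\shS_\beta)$ vanish for $n\ne0$.
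\item $\End(\shS_\beta)$ is isomorphic to $R(\beta)$ as a graded algebra.
The grading comes from rescaling the operators $x_i$.
\item Under this isomorphism the Hall product of sheaves corresponds to
induction of modules.
\end{enumerate}
In particular, the category of perfect complexes over any KLR algebra is a
full subcategory of a derived category of coherent sheaves. To my
knowledge this is the first realization of the non-symmetric KLR algebras
as Ext algebras of sheaves. It also covers the symmetric algebras with
arbitrary parameters, which lie outside the scope of \cite{VV,Rou2}.

Both the spaces and the sheaves have predecessors. For binomial $Q_{ij}$,
our relations are the commutation relations of Geiss, Leclerc and
Schr\"oer \cite{GLS1}. They used constructible functions on modules over
their algebras to obtain the enveloping algebra of the positive part in
finite type \cite{GLS3}. Potentials built from the same relations occur
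in the constructions of non-symmetric Yangians and quantum loop groups by
Yang and Zhao \cite{YZ} and by Varagnolo and Vasserot \cite{VV2}, which
take place in cohomology and $K$-theory. Hall products on derived
categories were developed for quivers with potential by P\u adurariu
\cite{Pad}. In simply laced type, Cautis, Kamnitzer and Licata \cite{CKL}
constructed categorical actions on coherent sheaves on quiver varieties.
The closest statement to ours is a theorem of Ben-Zvi, Chen, Helm and
Nadler \cite{BCHN}, which identifies an affine Hecke algebra with the
endomorphisms of a \emph{coherent Springer sheaf} on a stack of Langlands
parameters. I have borrowed their name for $\shS_\beta$. Their proof goes
through Hochschild homology, whereas ours is a direct calculation.

We recall the algebras in \S 1 and introduce the stacks in \S 2. The proof
occupies \S\S 4 and 5. In \S 4 we cut the Ext groups into contributions
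from Schubert cells, as in Kempf's Cousin complex \cite{Kempf}. Each
contribution looks very large, but all of it except one copy of a
polynomial ring has negative weight for a suitable one-parameter subgroup,
and so disappears on taking invariants. Weight estimates of this kind for
local cohomology go back to Teleman \cite{Tel}. This gives the vanishing
and the graded dimension of $\End(\shS_\beta)$. In \S 5 we construct
the generators of $R(\beta)$ as morphisms of sheaves and, as in \cite{VV},
recognize them by their action on polynomials. Since the dimension is
already known, no relations have to be checked.

\section{Quiver Hecke algebras}

Fix a field $\kk$ and a \emph{Cartan datum}: a finite set $I$ and a
symmetric integral bilinear form on $\ZZ I$ such that
\[
i\cdot i\in 2\ZZ_{>0},\qquad
c_{ij}:=2\,\frac{i\cdot j}{i\cdot i}\in\ZZ_{\le0}\quad (i\ne j).
\]
Every symmetrizable generalized Cartan matrix $(c_{ij})$ arises this way.
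Fix also polynomials $Q_{ij}\in\kk[u,v]$ with $Q_{ii}=0$ and
$Q_{ij}(u,v)=Q_{ji}(v,u)$. For $i\ne j$ we require $Q_{ij}$ to be
homogeneous of degree $-2\,i\cdot j$, where $\deg u=i\cdot i$ and
$\deg v=j\cdot j$, and to contain $u^{-c_{ij}}$ with non-zero coefficient.

Let $\beta=\sum_i\beta_i\,i\in\NN I$ and $n=\sum_i\beta_i$. Write $I^\beta$
for the set of words $\nu=(\nu_1,\ldots,\nu_n)$ in which each $i$ occurs
$\beta_i$ times. The symmetric group $S_n$, with simple transpositions
$s_k$, acts on $I^\beta$ by permuting places.

\begin{definition}
The \emph{quiver Hecke algebra} $R(\beta)$ is generated by orthogonal
idempotents $e(\nu)$, $\nu\in I^\beta$, with sum $1$, by elements
$y_1,\ldots,y_n$ commuting with each other and with the $e(\nu)$, and by
$\tau_1,\ldots,\tau_{n-1}$, subject to
\begin{align*}
\tau_ke(\nu)&=e(s_k\nu)\tau_k,\qquad
\tau_k\tau_l=\tau_l\tau_k\quad(|k-l|>1),\\
(\tau_ky_l-y_{s_k(l)}\tau_k)e(\nu)
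&=\delta_{\nu_k,\nu_{k+1}}(\delta_{l,k+1}-\delta_{l,k})e(\nu),\\
\tau_k^2e(\nu)&=Q_{\nu_k\nu_{k+1}}(y_k,y_{k+1})e(\nu),\\
(\tau_{k+1}\tau_k\tau_{k+1}-\tau_k\tau_{k+1}\tau_k)e(\nu)
&=\delta_{\nu_k,\nu_{k+2}}
\frac{Q_{\nu_k\nu_{k+1}}(y_k,y_{k+1})-Q_{\nu_k\nu_{k+1}}(y_{k+2},y_{k+1})}
{y_k-y_{k+2}}\,e(\nu).
\end{align*}
It is graded by $\deg y_ke(\nu)=\nu_k\cdot\nu_k$ and
$\deg\tau_ke(\nu)=-\nu_k\cdot\nu_{k+1}$.
\end{definition}

The geometry will depend on one further choice, which plays the part of
an orientation.

\begin{definition}
A \emph{quiver for $Q$} is a finite quiver without loops, with vertex set
$I$, together with a homogeneous polynomial $Q_h(u,v)$ for each arrow
$h:i\to j$, such that
\[
Q_{ij}(u,v)=P_{ij}(u,v)P_{ji}(v,u)\quad(i\ne j),\qquad
\text{where } P_{ij}:=\prod_{h:i\to j}Q_h.
\]
\end{definition}

Each $Q_h$ is then non-zero, of even degree. Such a quiver always exists:
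order $I$, and for $i<j$ take one arrow $h:i\to j$ with $Q_h=Q_{ij}$. We
fix a quiver for $Q$ from now on, and put
\[
m(\nu):=\frac12\sum_{k<l}\deg P_{\nu_l\nu_k},\qquad
\Pol_\beta:=\bigoplus_{\nu\in I^\beta}\kk[y_1,\ldots,y_n]\,1_\nu.
\]
Here $1_\nu$ has degree $-m(\nu)$, and $y_k$ has degree $\nu_k\cdot\nu_k$
in the summand indexed by $\nu$. Two facts about $R(\beta)$ will be used
in the proof of the main theorem.

\begin{theorem}[\cite{Rou1}, Theorem 3.7 and Proposition 3.12; see also
\cite{KL1,KL2}]
\label{KLRfacts}
\mbox{}
\begin{enumerate}
\item Choose a reduced expression for each $\sigma\in S_n$, and let
$\tau_\sigma$ be the corresponding product of the $\tau_k$. The elements
$\tau_\sigma y_1^{r_1}\cdots y_n^{r_n}e(\nu)$ form a basis of $R(\beta)$.
\item There is a faithful graded action of $R(\beta)$ on $\Pol_\beta$ in
which $e(\nu)$ is the projection to the summand indexed by $\nu$, the
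$y_k$ act by multiplication, and
\begin{equation}
\label{polrep}
\tau_k(f1_\nu)=\begin{cases}
\dfrac{s_kf-f}{y_k-y_{k+1}}\,1_\nu&\text{if $\nu_k=\nu_{k+1}$,}\\[3mm]
P_{\nu_k\nu_{k+1}}(y_{k+1},y_k)\,(s_kf)\,1_{s_k\nu}&\text{otherwise.}
\end{cases}
\end{equation}
\end{enumerate}
\end{theorem}

By (1), the graded dimension of $R(\beta)$ is given by
\begin{equation}
\label{KLRdim}
\dim_q e(\nu')R(\beta)e(\nu)=
\frac{\sum_{\sigma\nu=\nu'}q^{\deg(\sigma,\nu)}}
{\prod_{k=1}^n(1-q^{\nu_k\cdot\nu_k})},\qquad
\deg(\sigma,\nu):=-\!\!\sum_{\substack{k<l\\ \sigma(k)>\sigma(l)}}\!\!
\nu_k\cdot\nu_l .
\end{equation}

\section{Quiver representations with operators}

Let $V=\bigoplus_iV_i$ with $\dim V_i=\beta_i$, and set
\[
G=\prod_iGL(V_i),\qquad \fog=\bigoplus_i\End(V_i),\qquad
E=\bigoplus_{h:i\to j}\Hom(V_i,V_j).
\]
Writing $Q_h=\sum_{r,s}q_{h,r,s}u^rv^s$, define a $G$-equivariant map
\[
\mu:\fog\times E\to E,\qquad
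\mu(x,a)_h=\sum_{r,s}q_{h,r,s}\,x_j^s\,a_h\,x_i^r\quad(h:i\to j).
\]

\begin{definition}
Let $\foh\subseteq\fog$ and $F\subseteq E$ be linear subspaces with
$\mu(\foh\times F)\subseteq F$. We denote by
\[
A(\foh,F):=\kk[\foh\times F]\otimes\textstyle\bigwedge F^*
\]
the Koszul algebra of the map $\mu:\foh\times F\to F$. Thus the exterior
generators lie in cohomological degree $-1$, and $d\epsilon=\epsilon\circ\mu$
for $\epsilon\in F^*$. Put
\[
A:=A(\fog,E),\qquad \shX_\beta:=[\Spec A/G].
\]
\end{definition}

Each $A(\foh,F)$ is a quotient dg algebra of $A$. The algebra $A$ has a
second, \emph{internal}, grading, which the differential preserves. Linear
functions on $\End(V_i)$ have internal degree $i\cdot i$, linear functions
on $E$ have internal degree $0$, and the exterior generators belonging to
the arrow $h$ have internal degree $\deg Q_h$.

\begin{example}
\label{GLSexample}
If the Cartan matrix is symmetric and $Q_h=u-v$ for all $h$, a point of
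$\shX_\beta$ is a representation of the quiver together with an
endomorphism. In general, join $i<j$ by $g=\gcd(c_{ij},c_{ji})$ arrows,
each labelled by $u^{-c_{ij}/g}-v^{-c_{ji}/g}$. Up to transposing the
Cartan matrix, the equations $\mu=0$ are then the relations of
\cite{GLS1}, with the nilpotency conditions on the $x_i$ left out.
\end{example}

\begin{remark}
The equations $\mu=0$ need not define a complete intersection. For
instance, if no $Q_h$ is constant, they hold on $\{0\}\times E$, whose
dimension may exceed the expected dimension $\dim\fog$. So $\shX_\beta$ is
in general a derived stack. We shall only use it through equivariant dg
modules over $A$.
\end{remark}

Next we bring in flags. Choose a basis $(v_p)_{p\in\Pi_i}$ of each $V_i$,
indexed by a totally ordered set, and let $\Pi=\coprod_i\Pi_i$. We call
$i$ the \emph{colour} of $p\in\Pi_i$. Let $T\subseteq B\subseteq G$ be the
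diagonal and the upper triangular subgroups, with Lie algebras $\fot$ and
$\fob$, and let $W=\prod_iS_{\beta_i}$. Both $\fog$ and $E$ have a basis of
\emph{matrix units} $v_{p'}\mapsto v_p$. Since there are no loops, we have
$p\ne p'$ for every matrix unit of $E$.

For any total order $\prec$ on $\Pi$, let $\fob_\prec\subseteq\fog$ and
$E_\prec\subseteq E$ be spanned by the matrix units with $p\preceq p'$.
These are the maps preserving the complete flag in $V$ defined by $\prec$.
So $\mu(\fob_\prec\times E_\prec)\subseteq E_\prec$, and we can put
\[
A_\prec:=A(\fob_\prec,E_\prec).
\]
Reading off the colours in increasing order turns $\prec$ into a word. For
each $\nu\in I^\beta$ there is a unique order $\prec_\nu$ with word $\nu$
which extends the given orders on the $\Pi_i$, and $W$ permutes the
orders with word $\nu$ simply transitively. We have
$\fob_{\prec_\nu}=\fob$, and we write $E_\nu$ and $A_\nu$ for
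$E_{\prec_\nu}$ and $A_{\prec_\nu}$. Then
\[
\shX_\nu:=[\Spec A_\nu/B]
\]
is the stack of points of $\shX_\beta$ with an invariant flag of type
$\nu$. The eigenvalue of $x$ on the $k$th subquotient of the flag is a
$B$-invariant function $y_k\in A_\nu$. This identifies $\kk[\fot]$ with
$\kk[y_1,\ldots,y_n]$, in a way which depends on $\nu$.

Here are our conventions on derived categories. For a closed subgroup
$H\subseteq G$, let $D_H$ be the derived category of internally graded dg
$A$-modules with a compatible rational action of $H$. An object is
\emph{coherent} if its total cohomology is finitely generated over
$\kk[\fog\times E]$. The coherent objects of $D_G$ form the bounded
derived category of graded coherent sheaves on $\shX_\beta$. We write
$M\langle r\rangle$ for the internal shift, with
$M\langle r\rangle_s=M_{r+s}$, and
\[
\Ext_H^j(M,N):=\bigoplus_{r\in\ZZ}\Hom_{D_H}(M,N\langle r\rangle[j]).
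\]
For the trivial group we write $\Ext_A$. We use two standard facts; see
\cite{Jan}, Part I, for induction and rational cohomology.

\begin{itemize}
\item[(D1)] A coherent $M\in D_H$ has a resolution $\tilde M$ with an
exhaustive increasing filtration whose quotients are $A\otimes U_j[j]$,
$j\ge j_0$, for finite-dimensional graded $H$-modules $U_j$. If $N$ is
bounded below, $\Ext_H^*(M,N)$ is the hypercohomology of $H$ with
coefficients in $\Hom_A(\tilde M,N)$. Hence there is a spectral sequence
\[
H^i(H,\Ext_A^j(M,N))\Rightarrow\Ext_H^{i+j}(M,N),
\]
and $\Ext^*_H(M,-)$ commutes with increasing unions of complexes which are
uniformly bounded below.
\item[(D2)] For $K\subseteq H$, restriction $D_H\to D_K$ has the right
adjoint
\[
\RInd_K^HM=R\Gamma(H/K,H\times^KM).
\]
It is transitive, and $\RInd_K^H(N\otimes U)=N\otimes\RInd_K^HU$ for
$N\in D_H$ and a $K$-module $U$. It preserves coherence if $H/K$ is
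projective, and equals the exact functor $\Ind_K^H$ if $H/K$ is affine.
\end{itemize}

\section{Coherent Springer sheaves and the main theorem}

\begin{definition}
The \emph{coherent Springer sheaves} on $\shX_\beta$ are
\[
\shS_\nu:=\RInd_B^GA_\nu\,\langle m(\nu)\rangle,\qquad
\shS_\beta:=\bigoplus_{\nu\in I^\beta}\shS_\nu .
\]
\end{definition}

Up to the shift, $\shS_\nu$ is the derived direct image of the structure
sheaf under the map $\shX_\nu\to\shX_\beta$ forgetting the flag.

\begin{example}
Let $\beta=i+j$, with a single arrow $i\to j$. Then $G=T$, and $A$ is
quasi-isomorphic to $\kk[u,v,a]/(Q_{ij}(u,v)\,a)$. The two Springer
sheaves are the structure sheaves of this surface and of its component
$a=0$. Restriction maps the first to the second, and multiplication by
$Q_{ij}$ maps the second to the first. Both composites equal $Q_{ij}$,
which is the relation for $\tau_1^2$. For the Cartan matrix with
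$c_{ij}=-3$ and $c_{ji}=-2$, the other component is the product of a line
with a cuspidal cubic.
\end{example}

Springer sheaves can be multiplied. Let $\beta=\beta'+\beta''$. Let
$V'\subseteq V$ be spanned by the first $\beta_i'$ basis vectors of each
colour $i$, and let $P\subseteq G$, $\fop\subseteq\fog$ and
$E_P\subseteq E$ consist of the maps preserving $V'$. Let $A'$ and $A''$
be the Koszul algebras for $V'$ and $V/V'$. Projection to the diagonal
blocks commutes with $\mu$, so it makes $A'\otimes A''$ a dg subalgebra of
$A(\fop,E_P)$. The larger algebra is obtained by freely adjoining
polynomial and exterior generators, so tensoring with it preserves
quasi-isomorphisms. The \emph{Hall product} of sheaves $M'$ on
$\shX_{\beta'}$ and $M''$ on $\shX_{\beta''}$ is
\[
M'*M'':=\RInd_P^G\big(A(\fop,E_P)\otimes_{A'\otimes A''}(M'\otimes M'')\big)
\Big\langle\tfrac12\textstyle\sum_{i,j}\beta'_i\beta''_j\deg P_{ji}\Big\rangle .
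\]
On the algebraic side, concatenation of words gives a non-unital embedding
\begin{equation}
\label{concat}
R(\beta')\otimes R(\beta'')\to R(\beta),
\end{equation}
compatible with the inclusion
$\Pol_{\beta'}\otimes\Pol_{\beta''}\subseteq\Pol_\beta$. Induction of
modules is extension of scalars along \eqref{concat}.

We can now state our result. Its proof is completed in \S 5.

\begin{theorem}
\label{maintheorem}
For any field, Cartan datum, parameters $Q$, quiver for $Q$ and
$\beta\in\NN I$:
\begin{enumerate}
\item $\Ext_G^j(\shS_\beta,\shS_\beta)=0$ for $j\ne0$.
\item There is an isomorphism of graded algebras
\[
\Ext_G^0(\shS_\beta,\shS_\beta)\cong R(\beta),
\]
under which the projection to $\shS_\nu$ is $e(\nu)$, and multiplication by
the $k$th eigenvalue of $x$ is $y_k$.
\item There are isomorphisms $\shS_{\nu'}*\shS_{\nu''}\cong\shS_{\nu'\nu''}$
under which the map $\phi'\otimes\phi''\mapsto\phi'*\phi''$ on morphisms
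becomes \eqref{concat}.
\end{enumerate}
\end{theorem}

Let $\shP_\beta\subseteq D_G$ be the full subcategory of direct summands of
finite sums of the sheaves $\shS_\nu\langle r\rangle$.

\begin{corollary}
\label{maincorollary}
\mbox{}
\begin{enumerate}
\item $\shP_\beta$ is equivalent to the category of finitely generated
graded projective $R(\beta)$-modules, with the Hall product corresponding
to induction.
\item The thick subcategory of $D_G$ generated by $\shP_\beta$ is equivalent
to the category of perfect complexes of graded $R(\beta)$-modules.
\item The sum of the split Grothendieck groups of the $\shP_\beta$, with
the Hall product, is Lusztig's integral form of the positive part of the
quantum group of the Cartan datum.
\end{enumerate}
\end{corollary}

\begin{proof}
By Theorem \ref{maintheorem}, (2), the functor $\Ext_G^0(\shS_\beta,-)$ is
an equivalence from $\shP_\beta$ to graded projective right modules. By
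part (3) of the theorem, the Hall product of the images of two idempotents
is the image of their product under \eqref{concat}. This gives (1). Given
the vanishing in Theorem \ref{maintheorem}, (1), statement (2) is the
tilting theorem \cite{Kel}. Statement (3) follows from (1) and the theorem
of Khovanov and Lauda that the graded projective modules over the algebras
$R(\beta)$, with induction, have this integral form as Grothendieck ring;
see \cite{KL1,KL2}, and \cite{KK} for the formulation with general
parameters.
\end{proof}

The mechanism of the proof can be seen in a much smaller calculation,
that of the global sections of $\shS_\nu$. We do this first. For a word
$\nu$, choose a one-parameter subgroup $\lambda$ of $T$ whose weights on
the vectors $v_p$ strictly decrease along $\prec_\nu$. Then
\begin{equation}
\label{signs}
\parbox{0.82\textwidth}{an off-diagonal matrix unit of $\fog$ or $E$ has
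positive $\lambda$-weight if it lies in $\fob$ or $E_\nu$, and negative
$\lambda$-weight if it does not.}
\end{equation}

\begin{lemma}
\label{weightlemma}
Let $H=T\ltimes U$, where $U$ is a product of root subgroups of $B$. If
all $\lambda$-weights of a rational $H$-module $M$ are $\le0$, then
$H^0(H,M)=M^T$ and $H^j(H,M)=0$ for $j>0$.
\end{lemma}

\begin{proof}
Let $J\subseteq\kk[U]$ be the ideal of the identity. The cohomology is
computed by the $T$-invariant part of the normalized cochain complex of
$U$, whose $j$th term is $J^{\otimes j}\otimes M$. All $\lambda$-weights of
$J$ are negative, so there are no invariants for $j>0$.
\end{proof}

\begin{proposition}
\label{sections}
The space $\Gamma(\shS_\beta):=\Ext_G^0(A,\shS_\beta)$ is $\Pol_\beta$ as a
graded vector space.
\end{proposition}

\begin{proof}
By (D2), $\Ext_G^*(A,\RInd_B^GA_\nu)=H^*(B,A_\nu)$. By \eqref{signs}, every
generator of $A_\nu$ other than $y_1,\ldots,y_n$ has negative
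$\lambda$-weight. Applying Lemma \ref{weightlemma} to each term of the
complex $A_\nu$ gives $H^*(B,A_\nu)=\kk[y_1,\ldots,y_n]$.
\end{proof}

So the endomorphisms of $\shS_\beta$ act on $\Pol_\beta$. We will show that
this action is the one in Theorem \ref{KLRfacts}.

\section{Schubert cells and vanishing}

The aim of this section is the following statement.

\begin{theorem}
\label{vanishing}
For $\nu,\nu'\in I^\beta$, we have $\Ext_G^j(\shS_\nu,\shS_{\nu'})=0$ for
$j\ne0$, and
\[
\dim_q\Ext_G^0(\shS_\nu,\shS_{\nu'})=\dim_qe(\nu')R(\beta)e(\nu).
\]
\end{theorem}

We first replace $G$ by $B$. Let $d=\dim G/B$, and let $\omega$ be the
character $\det(\fog/\fob)^*$ of $B$, which defines the canonical bundle of
$G/B$. Here, and for all tangent and normal spaces in $G/B$, the internal
degree is zero.

\begin{lemma}
\label{duality}
If $M\in D_B$ is coherent and $N\in D_G$ is bounded below, then
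\[
\Ext_G^j(\RInd_B^GM,N)\cong\Ext_B^{j+d}(M,N\otimes\omega).
\]
\end{lemma}

\begin{proof}
Since $R\Gamma(G/B,\omega_{G/B})=\kk[-d]$, (D2) gives
$\RInd_B^G(N\otimes\omega)[d]=N$. So applying $\RInd_B^G$ defines a natural
map from the right-hand side to the left. For $M=A\otimes U$ with $U$
finite-dimensional, it is obtained by applying $H^j(G,-\otimes N)$ to the
Serre duality isomorphism
\[
\RInd_B^G(U^*\otimes\omega)[d]\to(\RInd_B^GU)^*.
\]
Hence it is an isomorphism for each finite stage of the resolution in (D1).
As $N$ is bounded below and $\RInd_B^G$ has cohomological dimension at most
$d$, for fixed $j$ a sufficiently late stage computes both sides for $M$.
\end{proof}

Next we compare two fixed flags, ignoring the group except for $T$. Let
$\prec$ be the order $\prec_\nu$, with $\lambda$ as in \eqref{signs}, and
let $\prec'$ be any total order on $\Pi$. Let $\Delta_\fog$ be the set of
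matrix units in $\fob_{\prec'}$ but not in $\fob$, and $\Delta_E$ the set
of those in $E_{\prec'}$ but not in $E_\nu$. Put $\ell=\#\Delta_\fog$, let
$\delta$ be the sum of the $T$-weights of the elements of $\Delta_\fog$,
and put
\begin{equation}
\label{geomdegree}
g(\prec'):=\sum_{e\in\Delta_E}\deg Q_{h(e)}-\sum_{e\in\Delta_\fog}i(e)\cdot i(e).
\end{equation}
Here $h(e)$ and $i(e)$ are the arrow and the vertex to which $e$ belongs.

\begin{lemma}
\label{localext}
All $\lambda$-weights of $\Ext_A^*(A_\nu,A_{\prec'})\otimes\kk_{-\delta}$
are $\le0$. The part of $\lambda$-weight zero lies in cohomological degree
$\ell$, is fixed by $T$, and has graded dimension
$q^{g(\prec')}\dim_q\kk[\fot]$.
\end{lemma}

\begin{proof}
The algebra $A$ has a generator $x_e$ for each matrix unit $e$ of $\fog$,
and generators $a_e,\epsilon_e$ for each matrix unit $e$ of $E$. The
$T$-weight of each is opposite to that of $e$. We pass to $A_\nu$ by
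setting to zero the generators with $e\notin\fob$ or $e\notin E_\nu$.

We resolve $A_\nu$ by Tate's method \cite{Tate}. For $e\notin\fob$, adjoin
to $A$ an exterior variable $\xi_e$ with $d\xi_e=x_e$. For $e\notin E_\nu$,
adjoin an exterior variable $\eta_e$ with $d\eta_e=a_e$. For
$e\notin E_\nu$, the function $d\epsilon_e$ vanishes on $\fob\times E_\nu$,
so we can write
\[
d\epsilon_e=\sum_{e'\notin\fob}f_{ee'}x_{e'}+\sum_{e'\notin E_\nu}f'_{ee'}a_{e'},
\]
with coefficients homogeneous for $T$ and for the internal grading. Adjoin
a divided power variable $\theta_e$ of cohomological degree $-2$ with
\[
d\theta_e=\epsilon_e-\sum f_{ee'}\xi_{e'}-\sum f'_{ee'}\eta_{e'} .
\]
Call the resulting dg algebra $\tilde A$.

Filter $\tilde A$, $A$, $A_\nu$ and $A_{\prec'}$ by the total degree in the
variables $\epsilon$ and $\theta$. In the associated graded of $\tilde A$
the differential is
\[
d\epsilon_e=0,\qquad d\xi_e=x_e,\qquad d\eta_e=a_e,\qquad d\theta_e=\epsilon_e .
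\]
The filtration is finite in each cohomological degree, so
$\tilde A\to A_\nu$ is a quasi-isomorphism. The induced filtration of
$\Hom_A(\tilde A,A_{\prec'})$ is also finite in each cohomological degree,
because $A_{\prec'}$ is bounded. We obtain a convergent spectral sequence,
compatible with $T$ and with the internal grading. Its first page is the
Ext group which we would get if $\mu$ were zero.

That page is a tensor product over all matrix units $e$. The factor for $e$
is an Ext group over $C=\kk[x_e]$ or $C=\kk[a_e]\otimes\bigwedge(\epsilon_e)$.
Its first argument is $C$ if $e$ preserves the flag of $\prec$, and $\kk$
otherwise. Its second argument is determined in the same way by $\prec'$.
There are four cases.
\begin{enumerate}
\item \emph{$e$ preserves both flags.} The factor is $C$. If $e$ is
diagonal, $T$ acts trivially, and these factors together give $\kk[\fot]$.
Otherwise, by \eqref{signs}, $C$ is the sum of $\kk$ and a part of
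negative $\lambda$-weight.
\item \emph{$e$ preserves only the first flag.} The factor is $\kk$.
\item \emph{$e$ preserves neither flag.} The factor $\Ext_C^*(\kk,\kk)$ is
dual to the span of the monomials in $\xi_e$, or in $\eta_e$ and
$\theta_e$. Its weights are non-negative multiples of the weight of $e$.
By \eqref{signs}, it is again the sum of $\kk$ and a part of negative
$\lambda$-weight.
\item \emph{$e$ preserves only the second flag.} The factor
$\Ext_C^*(\kk,C)$ is one-dimensional. For $e\in\Delta_\fog$, it is
spanned by the map $\xi_e\mapsto1$. This has cohomological degree $1$,
internal degree $-i(e)\cdot i(e)$, and the weight of $e$. For
$e\in\Delta_E$, it is the tensor product of
$\Ext^1_{\kk[a_e]}(\kk,\kk[a_e])$ with the socle of the self-injective
algebra $\bigwedge(\epsilon_e)$, so it is spanned by the map
$\eta_e\mapsto\epsilon_e$. This has cohomological degree $0$, internal
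degree $\deg Q_{h(e)}$, and weight $0$.
\end{enumerate}
Multiplying the factors, we find that the lemma holds for the first page.
After the twist by $-\delta$, the part of $\lambda$-weight zero lies in the
single cohomological degree $\ell$. So it neither receives nor emits a
differential, and the lemma follows.
\end{proof}

Note that in case (4) the contributions of $\eta_e$ and $\epsilon_e$ to the
weight and to the cohomological degree cancel. This is where we use that
$\shX_\beta$ has one equation for each coordinate on $E$.

\begin{proof}[Proof of Theorem \ref{vanishing}]
We leave out the shifts by $m(\nu)$ and $m(\nu')$ until the last step. Let
$\shA=G\times^BA_{\nu'}$. This is a bounded complex of locally free sheaves
on $G/B$, on which $A$ acts $\shO_{G/B}$-linearly. By Lemma \ref{duality},
we have to compute
\begin{equation}
\label{tocompute}
\Ext_B^{j+d}\big(A_\nu,R\Gamma(G/B,\shA)\otimes\omega\big).
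\end{equation}

Filter $G/B$ by closed $B$-stable subsets, adding one Schubert cell
$C_w=BwB/B$ at a time. The local cohomology triangles exhibit
$R\Gamma(G/B,\shA)\in D_B$ as an iterated extension of the objects
$R\Gamma_{C_w}(\shA)$, $w\in W$.

Fix $w$, and let $\prec'$ be the translate of $\prec_{\nu'}$ by $w$. We use
the notation of Lemma \ref{localext} for this order. The fibre of $\shA$ at
the point $wB$ is $A_{\prec'}$, and the stabilizer of this point in $B$ is
$H=B\cap wBw^{-1}$. The cell $C_w=B/H$ is an affine space of dimension
$\ell$, whose normal space at $wB$ is
\[
N=\fog/(\fob+\fob_{\prec'}).
\]
By \eqref{signs}, all $\lambda$-weights of $N$ are negative. Also
\begin{equation}
\label{dets}
\det N\otimes\omega=\det\big((\fob+\fob_{\prec'})/\fob\big)^*=\kk_{-\delta}.
\end{equation}

Since $C_w$ is smooth of codimension $d-\ell$, the local cohomology sheaves
of $\shO_{G/B}$ along $C_w$ vanish except in degree $d-\ell$. Filter the
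remaining one by the annihilators of the powers of the ideal of $C_w$. The
quotients are the $B$-equivariant vector bundles on $C_w$ with fibres
$(\Sym^rN^*)^*\otimes\det N$, $r\ge0$. As $C_w$ is affine, it follows that
$R\Gamma_{C_w}(\shA)[d-\ell]$ is represented by a bounded complex with an
exhaustive increasing filtration whose quotients are
\[
\Ind_H^B\big(A_{\prec'}\otimes(\Sym^rN^*)^*\otimes\det N\big),\qquad r\ge0.
\]
By (D2) and \eqref{dets}, the $r$th quotient contributes
\begin{equation}
\label{piece}
\Ext_H^{j+\ell}\big(A_\nu,A_{\prec'}\otimes\kk_{-\delta}\otimes(\Sym^rN^*)^*\big)
\end{equation}
to \eqref{tocompute}.

We evaluate \eqref{piece} with the spectral sequence of (D1). By Lemma
\ref{localext}, the coefficient module
\[
\Ext_A^*(A_\nu,A_{\prec'})\otimes\kk_{-\delta}\otimes(\Sym^rN^*)^*
\]
has $\lambda$-weights $\le0$, and $<0$ if $r>0$. So by Lemma
\ref{weightlemma}, the group \eqref{piece} is zero unless $r=0$ and $j=0$,
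and in that case its graded dimension is $q^{g(\prec')}\dim_q\kk[\fot]$.
By (D1) we may pass to the union over $r$.

Thus each cell contributes only to $j=0$. The long exact sequences now show
that \eqref{tocompute} vanishes for $j\ne0$. Restoring the shifts, they
also give
\begin{equation}
\label{geomdim}
\dim_q\Ext_G^0(\shS_\nu,\shS_{\nu'})
=\dim_q\kk[\fot]\cdot\sum_{\prec'}q^{g(\prec')+m(\nu)-m(\nu')},
\end{equation}
where $\prec'$ runs over all orders with word $\nu'$.

It remains to compare this with \eqref{KLRdim}. Given $\prec'$, let
$\sigma\in S_n$ take the position of each $p\in\Pi$ for $\prec_\nu$ to its
position for $\prec'$. This is a bijection onto the set of $\sigma$ with
$\sigma\nu=\nu'$. Let $b_+$ be the first sum in \eqref{geomdegree}, and let
$b_-$ be the same sum over the matrix units in $E_\nu$ but not in
$E_{\prec'}$. A matrix unit occurs in one of these two sums exactly when the
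two orders disagree on its source and target. Therefore
\[
b_++b_-=-2\sum_{\substack{k<l,\ \sigma(k)>\sigma(l)\\ \nu_k\ne\nu_l}}\nu_k\cdot\nu_l,
\qquad b_+-b_-=2m(\nu')-2m(\nu).
\]
The elements of $\Delta_\fog$ correspond to the inversions of $\sigma$ with
$\nu_k=\nu_l$. Hence
\[
g(\prec')+m(\nu)-m(\nu')
=\frac{b_++b_-}{2}-\sum_{e\in\Delta_\fog}i(e)\cdot i(e)=\deg(\sigma,\nu),
\]
and \eqref{geomdim} agrees with \eqref{KLRdim}.
\end{proof}

\section{Construction of the generators}

By Proposition \ref{sections}, taking global sections gives a homomorphism
of algebras
\[
\Phi:\Ext_G^0(\shS_\beta,\shS_\beta)\to\End_\kk(\Pol_\beta)
\]
which preserves degrees. Its image contains the operators $e(\nu)$. It also
contains the operators $y_ke(\nu)$, since multiplication by $y_k$ is a
$B$-equivariant endomorphism of the dg module $A_\nu$. We now produce the
two kinds of operator in \eqref{polrep}.

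\begin{lemma}
\label{distinct}
If $\nu_k\ne\nu_{k+1}$, then $\tau_ke(\nu)$ lies in the image of $\Phi$.
\end{lemma}

\begin{proof}
Put $i=\nu_k$, $j=\nu_{k+1}$ and $\nu'=s_k\nu$. Let $p$ and $p'$ be the
elements of $\Pi$ in positions $k$ and $k+1$ for $\prec_\nu$. The order
$\prec_{\nu'}$ is obtained by exchanging them. Write $z,z'\in\kk[\fot]$ for
the diagonal entries of $x$ at $p$ and $p'$.

The space $E_{\nu'}$ is obtained from $F_0:=E_\nu\cap E_{\nu'}$ by adding the
matrix units $v_p\mapsto v_{p'}$, one for each arrow $h:i\to j$. Adding them
one at a time gives a chain
\[
F_0\subset F_1\subset\cdots\subset F_c=E_{\nu'}.
\]
Because $p$ and $p'$ are adjacent, for $x\in\fob$ and $a\in E_{\nu'}$ the
$(p',p)$ entry of $x_j^sa_hx_i^r$ is $(z')^sz^r$ times the $(p',p)$ entry of
$a_h$. For the same reason $B$ acts on that entry by a character. So each
$F_t$ is $B$-stable and satisfies $\mu(\fob\times F_t)\subseteq F_t$. Put
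$A_t=A(\fob,F_t)$. As in Proposition \ref{sections}, we have
$H^*(B,A_t)=\kk[\fot]$, and the restriction maps $A_\nu\to A_0$ and
$\rho_t:A_t\to A_{t-1}$ induce the identity on $\kk[\fot]$.

We need morphisms in the direction opposite to $\rho_t$. Let $e$ be the
matrix unit added at step $t$, and $h$ its arrow. By the previous
paragraph,
\[
C:=\kk[\fot][a_e]\otimes\textstyle\bigwedge(\epsilon_e),\qquad
d\epsilon_e=Q_h(z,z')\,a_e,
\]
is a $B$-stable dg subalgebra of $A_t$. Since $Q_h\ne0$, it is
quasi-isomorphic to its quotient
\[
\bar C=\kk[\fot][a_e]/(Q_h(z,z')a_e).
\]
Multiplication by $Q_h(z,z')$ is a well-defined $B$-equivariant map from
$\kk[\fot]=\bar C/(a_e)$ to $\bar C$. So in the equivariant derived category
of $C$ we have a morphism $\kk[\fot]\to C$ such that the composite
$C\to\kk[\fot]\to C$ is multiplication by $Q_h(z,z')$.

Now $A_t$ is obtained from $C$ by freely adjoining polynomial and exterior
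generators. Hence the functor $A_t\otimes_C-$ preserves quasi-isomorphisms,
and it takes $\kk[\fot]$ to $A_{t-1}$. We get a morphism
$\gamma_t:A_{t-1}\to A_t$ in $D_B$, of internal degree $\deg Q_h$, with
$\gamma_t\rho_t=Q_h(z,z')$. So $\gamma_t$ acts on $\kk[\fot]$ by
multiplication by $Q_h(z,z')$.

Apply $\RInd_B^G$ to the composite
\[
A_\nu\to A_0\xrightarrow{\gamma_1}A_1\to\cdots\xrightarrow{\gamma_c}A_c=A_{\nu'}.
\]
The resulting morphism $\shS_\nu\to\shS_{\nu'}$ acts on $\kk[\fot]$ by
multiplication by $P_{ij}(z,z')$. In the coordinates attached to $\nu$ we
have $(z,z')=(y_k,y_{k+1})$, and in those attached to $\nu'$ we have
$(z,z')=(y_{k+1},y_k)$. So this is the second formula in \eqref{polrep}.
\end{proof}

\begin{lemma}
\label{equal}
If $\nu_k=\nu_{k+1}$, then $\tau_ke(\nu)$ lies in the image of $\Phi$.
\end{lemma}

\begin{proof}
Let $P\supset B$ be the stabilizer of the flag with its $k$th subspace
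omitted, and $\fop$ its Lie algebra. Then $P/B\cong\PP^1$. Since the quiver
has no loops, $E_\nu$ is the space of all $a\in E$ preserving this partial
flag. So it is $P$-stable and $A(\fop,E_\nu)$ is defined. We have
\[
A_\nu=A(\fop,E_\nu)\otimes_{\kk[\fop]}\kk[\fob].
\]

Consider the exact sequence
\[
0\to\kk[\fop]\otimes(\fop/\fob)^*\to\kk[\fop]\to\kk[\fob]\to0,
\]
in which the line $(\fop/\fob)^*\subset\kk[\fop]$ has internal degree
$\nu_k\cdot\nu_k$. As a character of $B$, this line defines the canonical
bundle of $\PP^1$. So the higher derived inductions of $\kk[\fob]$ to $P$
vanish, and there is an exact sequence
\[
0\to\kk[\fop]\to\Ind_B^P\kk[\fob]\to\kk[\fop]\langle-\nu_k\cdot\nu_k\rangle\to0 .
\]
The $B$-invariant function $y_k$ gives a $P$-invariant element of the middle
term, of degree $\nu_k\cdot\nu_k$. It does not come from $\kk[\fop]$, since
a $P$-invariant function on $\fop$ restricts to an $s_k$-invariant function
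on $\fot$. So it maps to a generator of the last term, and $1,y_k$ is a
basis of the middle term over $\kk[\fop]$.

Each term of the complex $A_\nu$ is the tensor product of $\kk[\fob]$ with a
$P$-module. We conclude that
\[
\RInd_B^PA_\nu=A(\fop,E_\nu)\cdot1\ \oplus\ A(\fop,E_\nu)\cdot y_k
\]
as $P$-equivariant dg modules. Take the endomorphism $f+f'y_k\mapsto-f'$ and
apply $\RInd_P^G$. We obtain an endomorphism of $\shS_\nu$ whose action on
$\kk[\fot]$ sends $1$ to $0$ and $y_k$ to $-1$. This action is linear over
$\kk[\fot]^{s_k}$, because every element of that ring extends to a
$P$-invariant function on $\fop$. These properties characterize the first
operator in \eqref{polrep}.
\end{proof}

\begin{proof}[Proof of Theorem \ref{maintheorem}]
Part (1) is contained in Theorem \ref{vanishing}.

For (2), regard $R(\beta)$ as a subalgebra of $\End_\kk(\Pol_\beta)$ by
Theorem \ref{KLRfacts}, (2). By Lemmas \ref{distinct} and \ref{equal} and
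the remarks before them, the image of $\Phi$ contains $R(\beta)$. By Theorem
\ref{vanishing}, the source of $\Phi$ has the same finite dimension as
$R(\beta)$ in each degree. Hence $\Phi$ is injective with image $R(\beta)$.

For (3), we use the notation from the definition of the Hall product. The
flag of type $\nu'\nu''$ passes through $V'$, and induces the flags of type
$\nu'$ and $\nu''$ on $V'$ and $V/V'$. So
\[
A_{\nu'\nu''}=A(\fop,E_P)\otimes_{A'\otimes A''}(A_{\nu'}\otimes A_{\nu''}).
\]
The functor $\RInd_B^P$ commutes with $A(\fop,E_P)\otimes_{A'\otimes A''}-$,
as one sees from a \v Cech complex on $P/B$. Also $P/B$ is the product of
the flag varieties for $V'$ and $V/V'$. The K\"unneth formula and
transitivity of induction now give
$\shS_{\nu'}*\shS_{\nu''}\cong\shS_{\nu'\nu''}$, the shift in the
definition of $*$ being $m(\nu'\nu'')-m(\nu')-m(\nu'')$.

Finally, the map $m\mapsto1\otimes m$ and (D2) give a map
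\[
\Gamma(M')\otimes\Gamma(M'')\to\Gamma(M'*M''),
\]
natural in $M'$ and $M''$. For $M'=\shS_{\nu'}$ and $M''=\shS_{\nu''}$ it is
the isomorphism of polynomial rings given by concatenating the variables.
By naturality, $\Phi(\phi'*\phi'')=\Phi(\phi')\otimes\Phi(\phi'')$. As $\Phi$
is injective, this identifies $\phi'*\phi''$ with the image of
$\phi'\otimes\phi''$ under \eqref{concat}.
\end{proof}

\section{Generalizations}

Let me close with what the theorem leaves open.

In the symmetric case, with $Q_h=u-v$, we now have two descriptions of one
algebra. One uses constructible sheaves on representations of a quiver, and
the other uses coherent sheaves on representations with an endomorphism.
In characteristic zero the first comes with the decomposition theorem, which
identifies the indecomposable projective modules with the canonical basis
\cite{VV,Rou2}. The second comes with no such statement. One should not
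expect it to, since in non-symmetric types the canonical basis can have
negative structure constants, while the indecomposable objects of
$\shP_\beta$ multiply positively. It would be useful to characterize these
objects by their supports.

I have also not treated the cyclotomic quotients of $R(\beta)$ \cite{KK}.
It is natural to look for them by adding a framing and restricting to a
stable locus. However, the stability condition should involve arrows in
both directions. For this one would replace $\shX_\beta$ by the
Landau--Ginzburg model on $\fog\times E\times E^*$ with potential
$\langle a^*,\mu(x,a)\rangle$, of the kind used in \cite{YZ,VV2}. I expect
the weight estimate of \S 4 to control local cohomology along the unstable
strata of this model, but that is not proved here.

Lastly, one may twist $A_\nu$ by a character of $B$ before inducing. Lemma
\ref{localext} and the decomposition into Schubert cells still apply, but
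the parts of negative weight can now contribute. The Ext algebras of these
twisted sheaves are natural candidates for a categorification of the
positive halves of quantum loop algebras in non-symmetric types.

\end{document}
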